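# The generalized Wehrl conjecture for compact Hermitian symmetric spaces and for SU(3)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lieb and Solovej conjectured that coherent states maximize every convex functional of the Husimi function, and proved this when the phase space is a projective space. We prove it for all compact Hermitian symmetric spaces, including Grassmannians and the manifolds of fermionic Gaussian states, and for every irreducible representation of SU(3). We determine the equality cases and deduce a Faber–Krahn inequality. On irreducible Hermitian symmetric spaces we also prove stability with the optimal exponent. The proof replaces the isoperimetric inequality by Hörmander's $L^2$ estimate for a vector bundle on the cone over phase space.

## 1. Introduction

Let $G$ be a compact, connected, simply connected Lie group. Let $V$ be a nontrivial irreducible unitary representation, with highest weight $\lambda$ and unit highest weight vector $v_\lambda$. The phase space is the complex projective manifold
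$$X=G\cdot o\subset\mathbb P(V),\qquad o=[v_\lambda],$$
with invariant probability measure $dx$. For $x\in X$, let $v_x$ be a unit vector on the line $x$ and let $P_x$ be the projection onto that line. These are the *coherent states*. The Husimi function of a density matrix $\rho$ is
$$Q_\rho(x)=\langle\rho v_x,v_x\rangle\in[0,1].$$
Its integral is $1/\dim V$. We write $Q_o=Q_{P_o}$.

The *generalized Wehrl conjecture* (see [LS2]) asserts that
$$\int_X\Phi(Q_\rho)\,dx\le\int_X\Phi(Q_o)\,dx\qquad\text{for every continuous convex }\Phi:[0,1]\to\mathbb R. \tag{W}$$

### Previous results

Lieb [L] proved Wehrl's entropy conjecture for the Heisenberg group. Lieb and Solovej proved (W) for SU(2) [LS1], and then for the symmetric representations of SU($n$) [LS2], where $X=\mathbb{CP}^{n-1}$.

Kulikov [Ku] proved the analogue for Bergman spaces of the disc, using the isoperimetric method of Nicola and Tilli [NT]. Sharp stability is due to Frank, Nicola and Tilli [FNT] for Fock space and to Melentijević [M] for the disc. The stability theorem of [M] for the complex ball assumes the analogue of (W) there, which is announced in a recent preprint of Kalaj [Ka]. All these phase spaces are flat or have rank one.

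For general compact $G$, Sugita [S] proved (W) for integer powers. Recently Zhang [Z] proved it for $s\log s$, for $s^q$ with $q>1$, and for $-s^q$ with $0<q<1$. These cases do not give (W) for $\Phi(s)=(s-\tau)_+$, which is the case that governs concentration on sets.

To my knowledge, (W) was not known for any simple compact group when $X$ is not a projective space. Both earlier methods meet obstacles:

- On symmetric spaces of higher rank, the superlevel sets of $Q_o$ are not geodesic balls.
- The majorization of quantum channels used in [LS1, LS2] fails for some representations of SU(3), as Reuvers [R] showed.

### New results

For simple $G$, say that $V$ is of *Hermitian type* if $X=G/K$ with $(G,K)$ a Hermitian symmetric pair. Equivalently, $\lambda=N\varpi$, where $N\ge1$ and $\varpi$ is the highest weight of a representation in the following table.

| $G$ | Representation | $X$ |
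|---|---|---|
| SU($n$) | $\Lambda^r\mathbb C^n$ | Grassmannian |
| Sp($n$) | last fundamental | Lagrangian Grassmannian |
| Spin($2n$) | half-spin | spinor variety |
| Spin($n$) | $\mathbb C^n$ | quadric |
| $E_6$, $E_7$ | dimension 27, 56 | the two exceptional spaces |

The first row covers all rectangular Young diagrams. For $N=1$, the coherent states in the first and third rows are the Slater determinants and the pure fermionic Gaussian states.

**Theorem 1.** *Suppose that $V$ is of Hermitian type, or is any irreducible representation of* SU(3), *or is an outer tensor product of such representations. Then* (W) *holds. If $\Phi$ is not affine, equality holds only when $\rho=P_x$ for some $x\in X$.*

**Corollary 2 (Faber–Krahn inequality).** *In the same cases, let $\Omega\subset X$ have measure $|\Omega|\in(0,1)$, and choose $\tau$ with $|\{Q_o>\tau\}|=|\Omega|$. Then*
$$\int_\Omega Q_\rho\,dx\le\int_{\{Q_o>\tau\}}Q_o\,dx .$$
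*Equality holds only if $\rho$ is coherent and $\Omega=\{Q_\rho>\tau\}$ up to a null set.*

This follows from Theorem 1 and the bound $\int_\Omega Q_\rho\le\tau|\Omega|+\int(Q_\rho-\tau)_+$. On a Grassmannian, the optimal sets are the translates of $\{z:\det(1+zz^*)<R\}$.

**Theorem 3 (stability).** *Let $V$ be of Hermitian type, and let $\Phi$ be continuous, convex and not affine. There is $c=c(V,\Phi)>0$ such that every density matrix satisfies*
$$\int_X\Phi(Q_o)\,dx-\int_X\Phi(Q_\rho)\,dx\ \ge\ c\,(1-\max Q_\rho)\ \ge\ \frac c4\,\min_x\|\rho-P_x\|_1^2 .$$

The exponent is optimal, but the constant is not explicit. On $\mathbb{CP}^n$ with $n\ge2$, stability was known under an additional hypothesis on $\Phi$ near $1$ [NRT1, NRT2], or for large $N$ [GO]. The case of non-symmetric representations is posed as an open problem in [GO].

I do not prove (W) for the remaining flag manifolds. Section 2 reduces that problem to a single moment bound.

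### Method

We start from the second variation along the Lie algebra, used by Zhang [Z] in the spirit of Frank and Lieb [FL]. For powers, homogeneity evaluates all its terms. For general $\Phi$ one term remains, which is an average of the moment map over level sets of the Husimi function. The new step is a sharp bound for this average.

We obtain that bound from Hörmander's estimate and a circle symmetry, a combination used by Berndtsson [B] and Cordero-Erausquin [CE]. For projective space, the bound is a complex analogue of an inequality of Fefferman, Jodeit and Perlman for convex sets [FJP].

## 2. Reduction to a moment bound

In Sections 2 and 3, $G$ and $V$ are arbitrary. Hermitian products are linear in the first variable. Fix an invariant inner product on $i\mathfrak g$, extend it bilinearly to $\mathfrak g_{\mathbb C}$, and regard $\lambda$ as an element of $i\mathfrak g$. Elements of $i\mathfrak g$ act as Hermitian operators. Put $\Lambda(k\cdot o)=\operatorname{Ad}_k\lambda$, so that
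$$\langle Hv_x,v_x\rangle=(\Lambda(x),H).$$

For $\psi\in V$, write $\psi(x)=\langle\psi,v_x\rangle$ and $Q=|\psi(x)|^2$. Let $(H_a)$ be an orthonormal basis of $i\mathfrak g$. The operator $\sum H_a^2$ is a scalar $C_V$. The highest weight identity $\sum H_av_x\otimes H_av_x=|\lambda|^2v_x\otimes v_x$ gives
$$\sum_a(H_a\psi)(x)^2=|\lambda|^2\psi(x)^2. \tag{1}$$

For a unit vector $\psi$, define $m\in i\mathfrak g$ by $(m,H)=\langle H\psi,\psi\rangle$. Then $|m|\le|\lambda|$, with equality only if $\psi$ is coherent. To see this, conjugate $m$ into the dominant chamber, where $|m|^2=\langle m\psi,\psi\rangle\le(\lambda,m)$. If $|m|=|\lambda|$, then $m=\lambda$ and $\psi\in\mathbb Cv_\lambda$.

Let $\theta\in C_c^\infty(0,\infty)$ be nonnegative, with $\int\theta(Q)Q\,dx>0$. Define $b=b(\psi,\theta)\in i\mathfrak g$ by
$$(b,H)\int_X\theta(Q)Q\,dx=\int_X\theta(Q)\operatorname{Re}\big[(H\psi)(x)\overline{\psi(x)}\big]\,dx. \tag{2}$$
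The bound we need is
$$|b(\psi,\theta)|\le|\lambda|\qquad\text{for all }\psi\in V\text{ and all such }\theta. \tag{M}$$
By bounded convergence, (M) extends to all continuous $\theta\ge0$, because both integrands in (2) vanish where $Q=0$.

Property (M) passes to outer tensor products. Indeed, by Fubini, each component of $b$ is an average of the corresponding vectors for that factor.

**Proposition 4.** *If* (M) *holds for $V$, then the conclusions of Theorem 1 hold for $V$.*

*Proof.* Put $F(\psi)=\int\Phi(Q)\,dx$.

**Step 1: a differential inequality.** Let $\Phi$ be a polynomial that is convex on $[0,1]$. For a unit vector $\psi$, set $S_a=H_a-(m,H_a)$ and
$$\mathcal LF(\psi)=\frac14\sum_a\frac{d^2}{ds^2}\Big|_{s=0}F\Big(\frac{e^{sS_a}\psi}{\|e^{sS_a}\psi\|}\Big)+dF(\psi)\big[m\psi-|m|^2\psi\big].$$
This defines a second-order operator with smooth coefficients on the unit sphere. Applied to any smooth function, it is nonpositive at a local maximum.

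By $G$-invariance, $F(e^{zS_a}\psi)$ depends only on $s=\operatorname{Re}z$. On this function, $\frac14\partial_s^2=\partial_z^2$. Also $\|e^{sS_a}\psi\|^2=1+2s^2\|S_a\psi\|^2+O(s^3)$. So the $a$-th term, including the factor $\frac14$, equals
$$\int_X\Big\{\Phi'(Q)\big[(S_a^2\psi)\bar\psi-\|S_a\psi\|^2Q\big]+\Phi''(Q)\big[(S_a\psi)\bar\psi\big]^2\Big\}dx .$$
We have $\sum S_a^2=C_V-2m+|m|^2$ and $\sum\|S_a\psi\|^2=C_V-|m|^2$. After summing and taking real parts, the $\Phi'$ terms cancel the $dF$ term. By (1),
$$\mathcal LF=\int_XQ\Phi''(Q)\Big\{(|\lambda|^2+|m|^2)Q-2\operatorname{Re}\big[(m\psi)\bar\psi\big]\Big\}dx .$$
Apply (M) with $\theta(s)=s\Phi''(s)$ on $[0,1]$. This gives
$$\mathcal LF\ge(|\lambda|-|m|)^2\int_XQ^2\Phi''(Q)\,dx. \tag{3}$$

**Step 2: pure states.** Let $\Phi$ be continuous, convex and not affine. Suppose that a non-coherent $\psi$ maximizes $F$ on the unit sphere.

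Choose polynomials $\Phi_n$, convex on $[0,1]$, that converge uniformly to $\Phi$ there. Bernstein polynomials will do. Let $F_n$ be the corresponding functionals, and let $\psi_n$ maximize $F_n-\|\cdot-\psi\|^4$ on the sphere. Then $\psi_n\to\psi$ and $\mathcal LF_n(\psi_n)\le o(1)$. Writing $Q_n=|\psi_n(x)|^2$, we get from (3) that
$$\int_XQ_n^2\,\Phi_n''(Q_n)\,dx\to0. \tag{4}$$

The function $Q$ has a zero, because every hyperplane meets $X$. Fix $0<s_1<s_2<\max Q$. Choose a nonempty open set $O\subset X$ and a one-parameter subgroup $(k_u)$ of $G$ such that, for large $n$, we have $Q_n<s_1$ on $O$ and $Q_n>s_2$ on $k_1O$. The derivatives $\partial_uQ_n(k_ux)$ are bounded by a constant $L$. Hence
$$\int_XQ_n^2\Phi_n''(Q_n)\,dx\ \ge\int_O\int_0^1\big(Q_n^2\Phi_n''(Q_n)\big)(k_ux)\,du\,dx\ \ge\ \frac{|O|s_1^2}{L}\big(\Phi_n'(s_2)-\Phi_n'(s_1)\big).$$
By (4), $\Phi$ agrees with an affine function $\ell$ on $[0,\max Q]$. On $[0,1]$ we have $\Phi\ge\ell$ and $\Phi\not\equiv\ell$. Since $Q_o$ is continuous with range $[0,1]$,
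$$F(\psi)=\int\ell(Q)=\int\ell(Q_o)<\int\Phi(Q_o).$$
This is a contradiction. So the maximizers are exactly the coherent vectors.

**Step 3: mixed states.** Diagonalize $\rho$, with positive eigenvalues $p_j$ and orthonormal eigenvectors $\psi_j$. Jensen's inequality and Step 2 give (W).

Equality forces $\psi_1$ to be coherent, say $\psi_1=v_x$. Then $|\psi_1(x)|=1$ and $\psi_j(x)=0$ for $j>1$. If $p_1<1$, then $\Phi(p_1)<p_1\Phi(1)+(1-p_1)\Phi(0)$, so Jensen's inequality is strict near $x$. Hence $p_1=1$. ∎

### A geometric formula for $b$

Give $X$ the Kähler form $\omega=i\partial\bar\partial\log|y|^2$ induced from $\mathbb P(V)$, and let $\Delta=\sum\omega^{\bar kj}\partial_j\bar\partial_k$. From now on,
$$g(s)=\int_s^\infty\theta(u)\,du .$$

**Lemma 5.** *Let $a$ be a real affine function on $i\mathfrak g$, and write $a(x)=a(\Lambda(x))$. Then*
$$a(b)\int_X\theta(Q)Q\,dx=\int_X\big[\theta(Q)Q\,a+g(Q)\,\Delta a\big]dx .$$

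*Proof.* Constants are trivial, so let $a(x)=\langle Hv_x,v_x\rangle$. At a given point choose holomorphic coordinates with lift $v+\sum z_je_j+O(|z|^2)$, where $v,e_1,e_2,\dots$ are orthonormal.

The vector $Hv$ is tangent to the cone over $X$, so $Hv=av+\sum\langle Hv,e_j\rangle e_j$. Also $\partial_ja=\langle e_j,Hv\rangle$ and $\bar\partial_jQ=\langle\psi,e_j\rangle\overline{\langle\psi,v\rangle}$. Therefore
$$(H\psi)\bar\psi=aQ+\sum_j\partial_ja\,\bar\partial_jQ .$$
Multiply by $\theta(Q)=-g'(Q)$ and integrate by parts. ∎

## 3. An inequality from Hörmander's estimate

Consider the truncated cone
$$Y=\{y\in V:0<|y|<1,\ [y]\in X\},\qquad t=-\log|y|^2 .$$
It carries the complete Kähler metric
$$i\partial\bar\partial(-\log t)=t^{-2}\,i\partial t\wedge\bar\partial t+t^{-1}\omega .$$
Give $Y$ the volume form $dv=dx\,dt\,d\vartheta/2\pi$, where $\vartheta$ is the phase of $y$.

Let $E\to X$ be a holomorphic vector bundle. Let $(h_t)_{t\ge0}$ be a smooth family of Hermitian metrics on $E$, with $h_t$ and $\dot h_t=\partial_th_t$ growing at most exponentially. The family defines a metric $h$ on the pullback of $E$ to $Y$. Call it *positive* if $h\otimes dv$ is a Nakano semipositive metric on $E\otimes K_Y^{-1}$.

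We shall check positivity as follows. Take coordinates $y=e^{c\zeta}v(z)$, with $v(z)$ a holomorphic lift and $c\ne0$ a real constant. Let $J(z)$ be the density of $dx$. Put $z_0=\zeta$, and expand the matrix of $Jh_t$ in a holomorphic frame of $E$:
$$\mathsf H+\sum_A(z_A\mathsf H_A+\bar z_A\mathsf H_A^*)+\sum_{A,B}z_A\bar z_B\mathsf H_{A\bar B}+\cdots .$$
The omitted terms are of type $(2,0)$, of type $(0,2)$, or of higher order. Nakano semipositivity at the origin means that, for all vectors $\xi_A$ in the fibre,
$$R(\xi):=\Big|\mathsf H^{-1/2}\sum_A\mathsf H_A\xi_A\Big|^2-\sum_{A,B}\langle\mathsf H_{A\bar B}\xi_A,\xi_B\rangle\ \ge0. \tag{5}$$

We use Hörmander's theorem in Demailly's form [D, Ch. VIII, Theorem 6.1]. Suppose that $(h_t)$ is positive, $\varphi$ is smooth and strictly plurisubharmonic on $Y$, and $\chi$ is smooth and plurisubharmonic. Then every $\bar\partial$-closed $E$-valued $(0,1)$-form $f$ can be written as $\bar\partial u$ with
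$$\int_Y|u|_h^2\,e^{-\varphi-\chi}dv\le\int_Y|f|^2_{h,\,i\partial\bar\partial\varphi}\,e^{-\varphi-\chi}dv, \tag{6}$$
provided the right side is finite.

**Proposition 6.** *Suppose that $H^0(X,E)=0$ and that $(h_t)$ is positive. For every smooth section $\sigma$ of $E$, every $\psi\in V$ and every nonnegative $\theta\in C_c^\infty(0,\infty)$,*
$$\int_X\Big[\theta(Q)Q\,|\sigma|^2_{h_0}+g(Q)\big(\dot h_0(\sigma,\sigma)+|\bar\partial\sigma|^2_{h_0,\omega}\big)\Big]dx\ \ge0. \tag{7}$$

*Proof.* Fix $\tau>0$ and an integer $M\ge1$, and put $\gamma(s)=\exp(-(s/\tau)^M)$. The function $\chi(y)=(|\langle y,\psi\rangle|^2/\tau)^M$ is smooth and plurisubharmonic, and $e^{-\chi}=\gamma(Qe^{-t})$.

For large $n$, put $\varphi=e^{n-n^2t}$ and $w=n^2\varphi\,\sigma$. Then
$$i\partial\bar\partial\varphi=n^4\varphi\,i\partial t\wedge\bar\partial t+n^2\varphi\,\omega,\qquad
|\bar\partial w|^2_{i\partial\bar\partial\varphi}=n^4\varphi|\sigma|^2+n^2\varphi|\bar\partial\sigma|_\omega^2 .$$
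For $f=\bar\partial w$, the right side of (6) is finite when $n$ is large. Let $u$ be the resulting solution.

All the data are invariant under $y\mapsto e^{i\vartheta}y$. By averaging, we may take $u$ invariant as well. Then $w-u$ is holomorphic and circle invariant, so it is constant on the punctured discs of $Y\to X$. It is therefore a holomorphic section of $E$ on $X$, and hence zero. Thus (6) holds with $u=w$.

Set $q(t)=e^{-\varphi}$, so that $q'=n^2\varphi q$ and $q''=n^4(\varphi^2-\varphi)q$. Define
$$A(t)=\int_X\gamma(Qe^{-t})|\sigma|_{h_t}^2dx,\qquad B(t)=\int_X\gamma(Qe^{-t})|\bar\partial\sigma|^2_{h_t,\omega}dx .$$
Inequality (6) now reads $\int_0^\infty(q''A-q'B)\,dt\le0$. Integrating by parts gives
$$q'(0)A(0)+\int_0^\infty q'\,(A'+B)\,dt\ge0 .$$
As $n\to\infty$, we have $q'(0)\to0$ and $\int_0^\infty q'\,dt\to1$. Moreover $q'\ge0$, and $q'\le n^2e^{-n^2t/2}$ for $t\ge2/n$. Hence $A'(0)+B(0)\ge0$. This is (7) with $(g,\theta)$ replaced by $(\gamma,-\gamma')$.

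Integrate this inequality against $\theta(\tau)\,d\tau$. We obtain (7) for the pair $(g_M,-g_M')$, where
$$g_M(s)=\int_0^\infty\theta(\tau)e^{-(s/\tau)^M}d\tau,\qquad
-sg_M'(s)=\int_0^\infty su^{-1/M}\,\theta(su^{-1/M})\,e^{-u}du .$$
As $M\to\infty$, these converge boundedly to $g(s)$ and $s\theta(s)$. ∎

Suppose now that an affine function $a$ satisfies
$$|\sigma|_{h_0}^2=a,\qquad\dot h_0(\sigma,\sigma)+|\bar\partial\sigma|^2_{h_0,\omega}=\Delta a. \tag{8}$$
Then Lemma 5 and Proposition 6 give $a(b)\ge0$. We next construct enough such data to prove (M).

## 4. Hermitian symmetric spaces

Let $V$ be of Hermitian type, and normalize long roots to have squared length $2$. Then $\lambda=N\varpi$, and
$$\mathfrak g_{\mathbb C}=\mathfrak n\oplus\mathfrak k_{\mathbb C}\oplus\mathfrak n^+$$
is the decomposition into the $-1,0,1$ eigenspaces of $\operatorname{ad}\varpi$.

Choose a basis $(A_i)$ of $\mathfrak n$ with $(A_i,A_j^*)=\delta_{ij}$. The sum of the roots of $\mathfrak n^+$ is $\sum[A_i^*,A_i]=p\varpi$ for some $p>0$. Write $Z=\sum z_iA_i$, and use the chart $z\mapsto e^Z\cdot o$. The following expansions are standard:
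$$\log|e^Zv_\lambda|^2=N|z|^2+O(|z|^3),\qquad J(z)/J(0)=1-p|z|^2+O(|z|^3).$$
The second is the first one applied to the anticanonical weight $p\varpi$. Moreover, $e^Z\cdot o=k_z\cdot o$ with $k_z=\exp(Z-Z^*+O(|z|^3))\in G$.

We use an auxiliary irreducible unitary representation $W$ of one of two kinds.

1. If $G$ is classical, $W$ is the defining representation or its dual in the first three rows of the table. For quadrics, $W$ is a spin or half-spin representation. In these cases $\varpi$ has exactly two eigenvalues on $W$.
2. If $G$ is $E_6$ or $E_7$, then $W=\mathfrak g_{\mathbb C}$.

**Proposition 7.** *On $W$, the least eigenvalue of $b$ is at least the least eigenvalue of $\lambda$.*

We prove this in §§4.1–4.4.

### 4.1. Algebraic preliminaries

Let $D$ be the action of $\varpi$ on $W$ minus its least eigenvalue. Write $W=W_0\oplus W_1\oplus W_2$, with $D=k$ on $W_k$. In case 1, $W_2=0$. The $A_i$ lower the degree by one, and the $A_i^*$ raise it by one.

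The operators
$$\alpha=\sum A_i^*A_i,\qquad\beta=\sum A_iA_i^*$$
on $W$ commute with $K$. Since $\beta-\alpha=-p\varpi$ and $\alpha=0$ on $W_0$,
$$\beta-\alpha=\beta_0-pD, \tag{9}$$
where the scalar $\beta_0$ is the value of $\beta$ on $W_0$.

Let $\operatorname{Cas}=\sum X_a^2$, for an orthonormal basis $(X_a)$ of $i\mathfrak k$. Then $\operatorname{Cas}+\alpha+\beta$ is the Casimir operator of $G$, so it is a scalar $C_W$.

In the adjoint representation, $\alpha=\beta=p$ on $\varpi$, so this scalar is $2p$. It follows that $\operatorname{Cas}=p$ on $\mathfrak n$. In case 2 it also follows that
$$0\le\alpha=\beta\le p\ \text{ on }W_1,\qquad\alpha=p\ \text{ on }W_2 .$$

For $\xi=\sum A_i\otimes\xi_i\in\mathfrak n\otimes W$, put $\delta\xi=\sum A_i\xi_i$. Then $\delta\delta^*=\beta$. Let $\Theta=\sum_a\operatorname{ad}X_a\otimes X_a$. Expanding $[A_i,A_j^*]$ in the basis $(X_a)$ gives
$$\langle\Theta\xi,\xi\rangle=\sum_{i,j}\langle[A_i,A_j^*]\xi_i,\xi_j\rangle=\sum_{i,j}\langle A_iA_j^*\xi_i,\xi_j\rangle-|\delta\xi|^2. \tag{10}$$

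We claim that
$$\Theta\ge\alpha-p\qquad\text{on }\mathfrak n\otimes W_1. \tag{11}$$
The $K$-module $W_0$ is irreducible, and in both cases all its weights have the same length. So it is minuscule. Its highest weight is therefore the least dominant weight in its coset modulo the root lattice of $K$.

The weights of $\mathfrak n\otimes W_1$ lie in that coset. So $\operatorname{Cas}$ on $\mathfrak n\otimes W_1$ is at least its value $C_W-\beta_0$ on $W_0$. By (9), $\operatorname{Cas}=C_W-2\alpha-\beta_0+p$ on $W_1$. Thus
$$2\Theta=\operatorname{Cas}_{\mathfrak n\otimes W_1}-\operatorname{Cas}_{\mathfrak n}-\operatorname{Cas}_{W_1}\ge2\alpha-2p,$$
which proves (11).

### 4.2. The bundle and its metrics

The space $E_o=W_1\oplus W_2$ is invariant under the stabilizer of $o$ in $G_{\mathbb C}$. It defines a homogeneous holomorphic subbundle $E\subset X\times W$.

A holomorphic section of $E$ is a constant vector in $\bigcap_xE_x$. This intersection is a proper invariant subspace of $W$. Hence $H^0(X,E)=0$.

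Put $s=t/N$, and let primes denote $d/ds$. Define a scalar $c(s)$ and an operator $C(s)$ on $W_1$ by
$$c(s)=\begin{cases}0&\text{in case 1},\\ \tfrac12e^{-ps/2}&\text{in case 2},\end{cases}
\qquad C'=\beta c-\alpha C,\qquad C(0)=1. \tag{12}$$
The operator $C$ is positive definite and is a function of $\alpha$. In particular, it commutes with $K$ and with $\Theta$. Let $h_t$ be the $G$-invariant metric given on $E_o$ by $\mathsf C=C\oplus c$.

In case 2, put $\Gamma=C'+\frac p2C$. From (12),
$$(C-2c)'=-\alpha(C-2c)+(p-\alpha)c,\qquad\Gamma'=-\alpha\Gamma,\qquad\Gamma(0)=\tfrac12(p-\alpha).$$
Hence $C\ge2c$ and $\Gamma\ge0$. In case 1, $C\ge2c$ is trivial.

### 4.3. Positivity

By invariance, it suffices to check (5) over $o$. Choose the fibre coordinate so that $s=s_0+\zeta+\bar\zeta-|z|^2+O(|z|^3)$. Use the holomorphic frame $w\mapsto e^Zw$, $w\in E_o$. We have
$$U:=k_z^{-1}e^Z=1+Z^*-\tfrac12[Z,Z^*]+\tfrac12Z^{*2}+O(|z|^3).$$
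Up to a constant factor and third-order terms, the matrix of $Jh_t$ is $(1-p|z|^2)\,U^*\mathsf C(s)U$, with $U$ restricted to $E_o$.

Let $\Pi$ be the orthogonal projection onto $E_o$. The holomorphic linear part of this matrix is $\zeta\mathsf C'+\Pi Z\mathsf C$. Its $(1,1)$ part is
$$|\zeta|^2\mathsf C''+\bar\zeta\,\Pi Z\mathsf C'+\zeta\,\mathsf C'Z^*+Z\mathsf CZ^*-\mathsf C[Z,Z^*]-|z|^2(\mathsf C'+p\mathsf C).$$
Write $\eta=\xi_0$ and $\xi=(\xi_i)_{i\ge1}$. The form (5) splits by degree into three blocks.

**Block 1: $\xi\in\mathfrak n\otimes W_1$.** By (10),
$$R=\big\langle\big((C-c)\Theta+C'+pC\big)\xi,\xi\big\rangle-c|\delta\xi|^2 .$$
By (11), (12) and (9),
$$(C-c)\Theta+C'+pC\ \ge\ (C-c)(\alpha-p)+\beta c-\alpha C+pC=c\beta_0 .$$
Since $\delta\delta^*=\beta_0$ on $W_0$, we have $|\delta\xi|^2\le\beta_0|\xi|^2$. So $R\ge0$.

**Block 2: $\xi\in\mathfrak n\otimes W_2$ and $\eta\in W_1$.** In case 1, $\xi=0$ and $C=e^{-\alpha s}$, so $R=0$.

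In case 2, (10) gives $\langle\Theta\xi,\xi\rangle=-|\delta\xi|^2$. Therefore
$$R=\big|C^{-1/2}(C'\eta+c\,\delta\xi)\big|^2-\langle C''\eta,\eta\rangle+pc\operatorname{Re}\langle\delta\xi,\eta\rangle-c|\delta\xi|^2+\tfrac p2c|\xi|^2 .$$
Write $\xi=\xi'+\delta^*w$, with $\delta\xi'=0$ and $w\in W_1$. Then $\delta\xi=\alpha w$ and $|\xi|^2=|\xi'|^2+\langle\alpha w,w\rangle$. Equation (12) gives
$$\Gamma=\alpha c+(\tfrac p2-\alpha)C,\qquad C'^2-CC''=\alpha c\,\Gamma .$$
Substituting these yields
$$R=\tfrac p2c|\xi'|^2+c\,\big\langle\alpha\Gamma C^{-1}(w+\eta),\,w+\eta\big\rangle\ge0 .$$

**Block 3: $\eta\in W_2$.** This occurs only in case 2, where $R=(c'^2/c-c'')|\eta|^2=0$.

So the family $(h_t)$ is positive.

### 4.4. The section

For $x=k\cdot o$, put $D_x=kDk^{-1}$. Thus $ND_x$ is the action of $\Lambda(x)$ on $W$ minus the least eigenvalue of $\lambda$. Given $e\in W$, set
$$\sigma(x)=D_xe\in E_x,\qquad a(x)=\langle D_xe,e\rangle .$$

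We verify (8). By equivariance, it suffices to do so at $o$ for an arbitrary $e=e_0+e_1+e_2$. In our chart,
$$D_z=D+Z+Z^*+[Z,Z^*]+O(|z|^3).$$
Hence $\bar\partial_j\sigma=A_j^*e$ and $N\Delta a=\langle(\beta-\alpha)e,e\rangle$. From (12),
$$\begin{aligned}
|\sigma|_{h_0}^2&=|e_1|^2+2|e_2|^2=a,\\
N\dot h_0(\sigma,\sigma)&=\langle(\tfrac12\beta-\alpha)e_1,e_1\rangle-p|e_2|^2,\\
N|\bar\partial\sigma|^2_{h_0,\omega}&=\beta_0|e_0|^2+\tfrac12\langle\beta e_1,e_1\rangle .
\end{aligned}$$
These formulas also hold in case 1, where $e_2=0$ and $\beta e_1=0$. The last two lines add up to $N\Delta a$. So (8) holds, and $a(b)\ge0$ for every $e$. This proves Proposition 7. ∎

### 4.5. Proof of (M)

*Classical groups.* Let $l_-<l_+$ be the two eigenvalues of $\lambda$ on $W$. Proposition 7, applied to $W$ and to its dual, gives $l_-\le b\le l_+$ on $W$. Hence
$$\operatorname{tr}_W(b-l_-)(l_+-b)\ \ge\ 0=\operatorname{tr}_W(\lambda-l_-)(l_+-\lambda).$$
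Both $b$ and $\lambda$ are traceless, so $\operatorname{tr}_Wb^2\le\operatorname{tr}_W\lambda^2$. Since $G$ is simple, this says $|b|\le|\lambda|$.

*Exceptional groups.* Conjugate $b$ into the dominant chamber. Proposition 7 says that the highest root takes a value at most $N$ on $b$. So $b/N$ lies in the fundamental alcove. The vertices of the alcove are $0$ and the points $\varpi_i/n_i$, where $\varpi_i$ are the fundamental weights and $n_i$ are the coefficients of the highest root. In Bourbaki's numbering, the squared lengths of the nonzero vertices are
$$E_6:\ \tfrac43,\tfrac12,\tfrac56,\tfrac23,\tfrac56,\tfrac43;\qquad
E_7:\ \tfrac12,\tfrac78,\tfrac23,\tfrac34,\tfrac56,1,\tfrac32 .$$
The maxima, $\frac43$ and $\frac32$, equal $|\varpi|^2$. Hence $|b|\le|\lambda|$.

## 5. All representations of SU(3)

Singular highest weights are of Hermitian type. So let $\lambda=\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3)$ with $\lambda_1>\lambda_2>\lambda_3$, and put
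$$N=\lambda_1-\lambda_3,\qquad\kappa=(\lambda_2-\lambda_3)/N\in(0,1).$$
Now $X$ is the manifold of flags $F_1\subset F_2\subset\mathbb C^3$. Let $(u_1,u_2,u_3)$ be an orthonormal basis adapted to the flag.

Take $E=F_2$, which has no nonzero holomorphic section. With $s=t/N$, define
$$h_t(w,w)=c_1|\langle w,u_1\rangle|^2+c_2|\langle w,u_2\rangle|^2,\qquad c_1=e^{-2s},\quad\kappa c_2'=c_1-c_2,\quad c_2(0)=1 .$$
Then $c_2>0$. The function $\ell=c_2'/c_2$ satisfies
$$1+\kappa\ell=c_1/c_2,\qquad\kappa\ell'=-(c_1/c_2)(\ell+2),\qquad\ell(0)=0 .$$
Hence $-2<\ell\le0$.

**Positivity.** Use the frame $f_1=(1,z_1,z_3)$, $f_2=(0,1,z_2)$, with $F_1=\mathbb Cf_1$. The density $J$ is proportional to $|f_1|^{-4}|f_1\wedge f_2|^{-4}$. To second order,
$$s=s_0+\zeta+\bar\zeta-(1-\kappa)|z_1|^2-\kappa|z_2|^2-|z_3|^2 .$$
By Gram–Schmidt, the value of $Jh_t$ on $w_1f_1+w_2f_2$ is, to second order, a constant times
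$$\begin{aligned}&c_1(s)\big(1-|z_1|^2-2|z_2|^2-3|z_3|^2\big)\,\big|w_1+(\bar z_1+z_2\bar z_3)w_2\big|^2\\
&\quad+c_2(s)\big(1-3|z_1|^2-|z_2|^2-4|z_3|^2\big)|w_2|^2 .\end{aligned}$$
Write $\xi_A=(\xi_{A1},\xi_{A2})$ for $A=0,1,2,3$. Formula (5) gives
$$\begin{aligned}R={}&\frac{c_1(\ell+2)}{\kappa}|\kappa\xi_{11}+\xi_{02}|^2+c_1|\xi_{31}-\xi_{22}|^2+2(1-\kappa)c_1|\xi_{21}|^2\\
&+c_2\big(2+(1-2\kappa)\ell\big)|\xi_{12}|^2+c_2(4+\ell)|\xi_{32}|^2 .\end{aligned}$$
Every coefficient is positive, so $(h_t)$ is positive.

**The moment bound.** Fix $e\in\mathbb C^3$. Put $p_j=|\langle e,u_j\rangle|^2$, $D_x=(\Lambda(x)-\lambda_3)/N$ and $\sigma=D_xe$. At $o$, in terms of matrix units,
$$\bar\partial_1D=(1-\kappa)E_{12},\qquad\bar\partial_2D=\kappa E_{23},\qquad\bar\partial_3D=E_{13}.$$
Therefore
$$|\sigma|^2_{h_0}=p_1+\kappa^2p_2,\qquad N\dot h_0(\sigma,\sigma)=-2p_1,\qquad N|\bar\partial\sigma|^2=(1-\kappa)p_2+(1+\kappa)p_3 .$$
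Proposition 6 gives
$$\int_X\Big[N\theta(Q)Q\,(p_1+\kappa^2p_2)+g(Q)\big(-2p_1+(1-\kappa)p_2+(1+\kappa)p_3\big)\Big]dx\ge0. \tag{13}$$

For $i<j$, rotating $u_i$ and $u_j$ within their span traces out a holomorphic sphere in $X$. The Laplacian of $p_i$ along it is $(p_j-p_i)/(\lambda_i-\lambda_j)$.

A sphere with $(i,j)=(2,3)$ is the phase space of an SU(2)-subrepresentation of highest weight $N\kappa$. On it, $Q$ is the function associated with the projection of $\psi$ to that subrepresentation. Apply (7) and (8) on each such sphere, using the data of Section 4 for $W=\mathbb C^2$, and average over $F_1$. This gives
$$\int_X\big[N\kappa\,\theta(Q)Q\,p_2+g(Q)(p_3-p_2)\big]dx\ge0. \tag{14}$$

Let $a=\langle D_xe,e\rangle=p_1+\kappa p_2$. The three spheres through a point are orthogonal, so
$$N\Delta a=\sum_{i<j}(p_j-p_i)=2(p_3-p_1).$$
Adding $1-\kappa$ times (14) to (13) therefore gives
$$\int_X\big[\theta(Q)Q\,a+g(Q)\Delta a\big]dx\ge0 .$$
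By Lemma 5, $b\ge\lambda_3$ as a Hermitian $3\times3$ matrix.

Passing to the complex conjugate representation replaces $b$ by $-b$ and $\lambda_3$ by $-\lambda_1$. So also $b\le\lambda_1$. Since $\operatorname{tr}b=\operatorname{tr}\lambda$, the three eigenvalues of $b$ are majorized by those of $\lambda$. Thus $|b|\le|\lambda|$.

We have now proved (M) in every case of Theorem 1, and Proposition 4 completes its proof. ∎

## 6. Stability

We prove Theorem 3 by combining the equality case with a Hessian computation. Compare [NRT2] for projective space. The second inequality in the theorem is the standard bound $\|\rho-P_x\|_1^2\le4(1-Q_\rho(x))$.

### 6.1. The $K$-types of $V$

We use the following results of Faraut and Korányi [FK]. Let $r$ be the rank of $X$ and $\mathsf a$ its root multiplicity. The polynomials on $\mathfrak n$ decompose into pairwise inequivalent irreducible $K$-modules $\mathcal P_{\mathbf m}$. These are indexed by partitions $m_1\ge\dots\ge m_r\ge0$, and $\mathcal P_{\mathbf m}$ is homogeneous of degree $|\mathbf m|$.

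The map $\psi\mapsto f(z)=\langle e^Zv_\lambda,\psi\rangle$ identifies $V$ antilinearly with $\bigoplus_{m_1\le N}\mathcal P_{\mathbf m}$. Under this map,
$$Q=|f|^2Q_o,\qquad Q_o=\prod_{j=1}^r(1+s_j^2)^{-N},$$
where the $s_j$ are the singular values of $z$. For $f\in\mathcal P_{\mathbf m}$ and integers $M\ge m_1$, the Faraut–Korányi expansion of the reproducing kernel gives
$$\frac{\int|f|^2Q_o^{M/N}dx}{\int Q_o^{M/N}dx}=\|f\|_{\rm Fock}^2\prod_{j=1}^r\prod_{i=1}^{m_j}\frac1{M-(i-1)+(j-1)\mathsf a/2}. \tag{15}$$

For a unit vector of type $\mathbf m$, let $Y_{\mathbf m}$ be the random variable $-\log Q_o$ under the probability measure $(\dim V)\,Q\,dx$. Let $G_{\mathbf m}$ be its distribution function.

Taking $M=N,2N,\dots$ in (15) computes all moments of $e^{-Y_{\mathbf m}}$, and these determine its law. They show that $Y_{\mathbf m}$ is distributed as $Y_0$ plus $|\mathbf m|$ independent exponential variables, with rates
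$$\big(N-(i-1)+(j-1)\mathsf a/2\big)/N .$$
The rate for $i=j=1$ is $1$. Removing that summand leaves a variable with distribution function $G_{\mathbf m}+G_{\mathbf m}'$. So for every $y>0$,
$$G_{\mathbf m}(y)<G_0(y)\quad(|\mathbf m|=1),\qquad G_{\mathbf m}(y)+G_{\mathbf m}'(y)<G_0(y)\quad(|\mathbf m|\ge2). \tag{16}$$

### 6.2. Proof of Theorem 3

By Theorem 1 and compactness, it suffices to treat small $\varepsilon=1-\max Q_\rho$. We may assume that the maximum is attained at $o$.

Choose a compact interval $I\subset(0,1)$ to which the measure $\Phi''$ gives positive mass. The function
$$\Phi(s)-\int_I(s-\tau)_+\,\Phi''(d\tau)$$
is convex. By Theorem 1, it therefore suffices to prove the estimate for $F_\tau(\rho)=\int(Q_\rho-\tau)_+dx$, uniformly in $\tau\in I$.

Relative to $V=\mathbb Cv_\lambda\oplus v_\lambda^\perp$, write
$$\rho=\begin{pmatrix}1-\varepsilon&w^*\\ w&\rho'\end{pmatrix}.$$
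Then $\operatorname{tr}\rho'=\varepsilon$ and $\rho'\ge ww^*$. Let $\varepsilon_{\mathbf m}$ be the trace of $\rho'$ on the $K$-type $\mathbf m$, and let $w_{\mathbf m}$ be the corresponding component of $w$. We have
$$\sum_{\mathbf m\ne0}\varepsilon_{\mathbf m}=\varepsilon,\qquad|w_{\mathbf m}|^2\le\varepsilon_{\mathbf m}.$$
Since $o$ is a critical point of $Q_\rho$, we also have $w_{\mathbf m}=0$ for $|\mathbf m|=1$.

The function $Q_o$ has no critical values in $(0,1)$. So $F_\tau(\rho)$ is jointly smooth in $(\tau,\rho)$ near $I\times\{P_o\}$. With $q=Q_\rho-Q_o=O(\sqrt\varepsilon)$, and $\delta$ now denoting the Dirac distribution,
$$F_\tau(\rho)-F_\tau(P_o)=\int_{\{Q_o>\tau\}}q\,dx+\frac12\int_X\delta(Q_o-\tau)\,q^2dx+O(\varepsilon^{3/2}).$$

The central circle of $K$ annihilates the terms linear in $w$, and those of type $w^2$ or $\bar w^2$. Schur's lemma diagonalizes the remaining terms. With $y=-\log\tau$, we obtain
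$$(\dim V)\big(F_\tau(\rho)-F_\tau(P_o)\big)=\sum_{\mathbf m\ne0}\Big[\varepsilon_{\mathbf m}\big(G_{\mathbf m}(y)-G_0(y)\big)+|w_{\mathbf m}|^2G_{\mathbf m}'(y)\Big]+O(\varepsilon^{3/2}).$$
By (16), the right side is at most $-c\varepsilon+O(\varepsilon^{3/2})$ for some $c>0$, uniformly in $\tau\in I$. This proves Theorem 3.

The same expansion shows that the deficit for $\Phi(s)=(s-\tau)_+$ is $O(\varepsilon)$, so the exponent cannot be improved. ∎
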